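\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,lmodern}
\usepackage{enumitem}
\setlist[enumerate]{label=\upshape(\arabic*)}
\usepackage{hyperref}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[subsection]{Remark}
\numberwithin{equation}{subsection}

\def\leq{\leqslant}
\def\geq{\geqslant}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\C{\mathbb C}
\def\F{\mathbb F}
\def\O{\mathcal O}
\def\m{\mathfrak m}
\def\p{\mathfrak p}
\def\g{\mathfrak g}
\def\Ac{\mathcal A}
\def\Ec{\mathcal E}
\def\Fc{\mathcal F}
\def\Ab{\mathbf A}
\def\s{\sigma}
\def\w{\omega}
\newcommand{\lege}[2]{\genfrac{(}{)}{}{}{#1}{#2}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Lie}{Lie}
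\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Root numbers with arbitrary ramification]{Root numbers of principally polarized $p$-adic abelian varieties with arbitrary ramification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Beyond dimension one, local root numbers of wildly ramified abelian varieties have been computed only for special classes. We prove formulas that apply to every principally polarized abelian variety over every $p$-adic field. For odd $p$, the root number is read off from the Tamagawa numbers and N\'eron differentials over two consecutive layers of a ramified cyclic $p$-extension. This follows from an analogue of the Kramer--Tunnell formula for all cyclic $p$-extensions. For $p=2$, we express the root number through those of elliptic curves attached to the $3$-torsion.
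\end{abstract}

\maketitle

\section*{Introduction}

The $L$-function of an abelian variety over a number field is expected to satisfy a functional equation whose sign gives the parity of the Mordell--Weil rank. This sign is a product of local root numbers, which are defined without reference to any conjecture \cite{Del73}. The factors at archimedean places and at places of good reduction are immediate. The problem is to compute the others.

Let $K/\Q_p$ be a finite extension and let $A/K$ be an abelian variety of dimension $g$. For $\ell\neq p$, the group $H^1(A_{\overline K},\Q_\ell)$ gives a complex Weil--Deligne representation. We write $\s_A$ for its Tate twist by $\frac12$, which is symplectic. For a character $\chi$ of finite order, the root number $w(A,\chi)$ is the $\epsilon$-factor of $\s_A\otimes\chi$ divided by its absolute value, and $w(A/K):=w(A,1)=\pm1$. The definition passes through Brauer induction, and it does not say how the sign depends on the geometry of $A$.

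For elliptic curves this is known by the work of Rohrlich \cite{Roh96}, Kobayashi \cite{Kob02} and T.~and V.~Dokchitser \cite{DD08,DD11}. In higher dimension, Sabitova \cite{Sab07} separated the toric contribution, Brumer--Kramer--Sabitova \cite{BKS18} treated semistable Jacobians, and Bisatt \cite{Bis19} settled the tame case. Wild ramification can occur for every $p\leq 2g+1$. There, formulas are available for special classes, such as varieties with real multiplication \cite{Mel19}, twisted Fermat quotients \cite{Yan26} and the curves $y^2=x^p+a$ \cite{Bis21}. Our starting point is the formula of Melninkas \cite{Mel21} for $5$-adic curves of genus two with maximal inertia image. We aim to remove all restrictions on the dimension and on the ramification.

\subsection{The main setup and results}
We call $A$ \textit{$p$-principal} if it has a polarization of degree prime to $p$. Jacobians are examples. Fix a nonzero invariant $g$-form $\w$ on $A/K$. For a finite extension $F/K$, let $c(A/F)$ be the Tamagawa number and let $\w_F^\circ$ generate the invariant $g$-forms on the N\'eron model over $\O_F$. We put
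\[C(A/F):=c(A/F)\cdot|\w/\w_F^\circ|_F\in\Q^\times .\]
This is the local factor of the Birch--Swinnerton-Dyer formula. A \textit{$p$-character} of $K$ is a character $\chi$ of $\Gamma_K=\Gal(\overline K/K)$ of finite $p$-power order. We write $K_\chi$ for the field that it cuts out and $a(\chi)$ for its conductor exponent.

\begin{thm}\label{thm:main}
Let $p$ be odd and let $A/K$ be $p$-principal. Let $\chi$ be a ramified $p$-character such that the upper ramification group $\Gamma_K^{a(\chi)-1}$ acts trivially on $H^1(A_{\overline K},\Q_\ell)$. Then
\[w(A/K)=(-1)^{\ord_p\left(C(A/K_\chi)/C(A/K_{\chi^p})\right)}.\]
\end{thm}

Any two consecutive and sufficiently high layers of the cyclotomic $\Z_p$-extension may thus be used. The Galois representation enters only through a bound for its ramification breaks. For example, the breaks of an abelian surface over $\Q_5$ are at most $5/4$, so the layers of degrees $5$ and $25$ serve for all curves of genus two over $\Q_5$.

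We deduce Thm.~\ref{thm:main} from a formula that holds for all $p$-characters. Let $\p$ be the prime of $\Q(\mu_{p^\infty})$ above $p$.

\begin{thm}\label{thm:twist}
Let $p$ be odd, let $A/K$ be $p$-principal, and let $\chi$ be any $p$-character. Then $w(A,\chi)$ is a $\p$-adic unit of $\Q(\mu_{p^\infty})$, and
\[w(A,\chi)\equiv w(A/K)\cdot\lege{-1}{k_K}^{g\,a(\chi)}\cdot(-1)^{\ord_p\left(C(A/K_\chi)/C(A/K_{\chi^p})\right)}\pmod{\p}.\]
\end{thm}

For $p=2$ such a congruence cannot detect a sign, and we do not obtain a formula in terms of N\'eron models. A simpler argument reduces this case to dimension one. Suppose that $A$ is $3$-principal. Let $M\subset A[3]$ be the orthogonal complement of the points fixed by wild inertia. Let $K'$ be the fixed field of a Sylow $2$-subgroup of $\Gal(K(M)/K)$, and let $e$ be the ramification index of $K'/K$. Let $t$ be the split toric rank of the reduction of $A$. Finally, let $n$ be the number of irreducible constituents of the Weil representation $\s_A$ that are ramified and tame, counted with multiplicity.

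\begin{thm}\label{thm:two}
Let $p=2$ and let $A/K$ be $3$-principal. Then $M$ is an orthogonal sum of planes permuted by $\Gamma_{K'}$. Let $M_i$ represent the orbits of these planes, let $K_i/K'$ be the field of definition of $M_i$, and let $\delta_i$ be the discriminant of $K_i/K'$. There are elliptic curves $E_i/K_i$ with $E_i[3]\simeq M_i$, and for any such curves
\[w(A/K)=(-1)^{t+n}\cdot\lege{q_K}{e}^{\Sw(\s_A)}\cdot\prod_i(-1,\delta_i)_{K'}\,w(E_i/K_i).\]
\end{thm}

\begin{rem}
For an elliptic curve over $\Q_p$ with $p\geq5$ and potentially good reduction, Thm.~\ref{thm:main} reads $w=(-1)^{\lfloor p\,v(\Delta)/12\rfloor}$, with $\Delta$ the minimal discriminant. This is Rohrlich's formula in the form given in \cite[Thm.~3.1]{DD10}. Thm.~\ref{thm:twist} is an odd-degree analogue of the formula of Kramer--Tunnell \cite{KT82} for quadratic extensions. Trihan--Wuthrich \cite{TW11} have a related formula for elliptic curves in characteristic $p$.

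The proof uses several known ideas. Dokchitser--Evans--Wiersema \cite{DEW21} observed, conjecturally over $\Q$, that functional equations of twists constrain the Birch--Swinnerton-Dyer quotient. Congruences between N\'eron models over close local fields were studied by Chai \cite{Cha00} and Chai--Yu \cite{CY01}, and \v Cesnavi\v cius--Imai \cite{CI16} applied close fields to the Kramer--Tunnell formula. Section~\ref{sect:vol} uses a parity argument for Lagrangian subgroups in the manner of \cite{KMR13}, and isogenies between Weil restrictions as in \cite{DD10}.
\end{rem}

\subsection{Structure of the paper}
Section~\ref{sect:signs} introduces the defect, which is the difference between the two sides of Thm.~\ref{thm:twist}. Section~\ref{sect:vol} shows that it is additive in abelian $p$-extensions and removes the toric part. Section~\ref{sect:charp} proves that it vanishes for isotrivial varieties in characteristic $p$. Section~\ref{sect:trunc} transfers this to highly ramified extensions of $K$. In Section~\ref{sect:proof} we descend to $K$ by Fourier inversion modulo $2$, and we treat $p=2$.

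\section*{Notation and conventions}

The field $K$ is always a finite extension of $\Q_p$. For a local field $F$ of residue characteristic $p$ we use the following notation.

\medskip
\begin{center}
\begin{tabular}{ll}
$v_F$, $|\cdot|_F$ & the normalized valuation and absolute value;\\
$\O_F$, $\m_F$, $k_F$ & the ring of integers, maximal ideal and residue field;\\
$q_F$, $\kappa_F$ & the order of $k_F$, and the class of $(q_F-1)/2$ in $\Z/2\Z$ ($p$ odd);\\
$\Gamma_F$, $I_F$, $\Gamma_F^u$ & the Galois, inertia and upper ramification groups;\\
$\varphi_F$ & a geometric Frobenius;\\
$a(\cdot)$, $\Sw(\cdot)$ & the Artin and Swan conductors;\\
$(\cdot,\cdot)_F$ & the quadratic Hilbert symbol;\\
$F_Y$ & the extension cut out by a finite group $Y$ of characters.
\end{tabular}
\end{center}
\medskip

Characters of $\Gamma_F$ are identified with characters of $F^\times$. We write $w(\tau)$ for the root number of a representation $\tau$, and refer to \cite{Roh94} for its formal properties. The length of a finite $\Z_p$-module is denoted by $\len$. Congruences between integers are modulo $2$ unless stated otherwise. We give $\O_F$ volume $1$, so that
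\[\vol(A(F),|\w|)=C(A/F)\cdot L(A/F,1)^{-1},\]
where $L(A/F,s)$ is the local Euler factor. In Sections \ref{sect:signs}--\ref{sect:trunc}, $p$ is odd and $A$ is $p$-principal.

\section{Root numbers and cyclotomic signs}\label{sect:signs}

In this section $F$ may have characteristic $0$ or $p$.

\subsection{The sign of a cyclotomic number}
If $z\in\Q(\mu_{p^\infty})$ satisfies $z\bar z=1$, then $z\equiv(-1)^{s(z)}\bmod\p$ for a unique $s(z)\in\Z/2\Z$. The homomorphism $s$ is Galois invariant and vanishes on $\mu_{p^\infty}$. For $m\geq1$ and $x\in\Q(\mu_{p^m})^\times$ we have
\begin{equation}\label{eq:sign}
s(x/\bar x)\equiv\ord_p N_{\Q(\mu_{p^m})/\Q}(x).
\end{equation}
Indeed, both sides vanish on $\p$-adic units and are odd on the uniformizer $1-\zeta$.

Let $\tau$ be a representation of $\Gamma_F$ with finite image and traces in $\Q(\mu_{p^\infty})$. For an additive character of level $0$, its $\epsilon$-factor $x$ lies in $\Q(\mu_{p^\infty})$ and satisfies $x\bar x=q_F^{a(\tau)}$. Since $w(\tau)^2=x/\bar x$, we obtain
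\begin{equation}\label{eq:square}
s(w(\tau)^2)=\kappa_F\,a(\tau).
\end{equation}

\subsection{Twisted root numbers}
Let $\chi$ be a $p$-character of $F$. Then $w(A,\chi)$ is the $\epsilon$-factor of $H^1(A)(1)\otimes\chi$ for the self-dual measure. The Weil--Deligne representation of $H^1(A)(1)$ has even dimension, and its class is fixed by $\Aut(\C)$. As $\epsilon$-factors are $\Aut(\C)$-equivariant, $w(A,\chi)$ lies in $\Q(\mu_{p^\infty})$. A change of additive character multiplies it by a value of $\chi$. Hence
\[r_F(\chi):=s\big(w(A,\chi)\,w(\chi)^{-2g}\big)=s(w(A,\chi))+g\,\kappa_F\,a(\chi)\]
is well defined, and it depends only on the group generated by $\chi$.

Let $Y$ be a finite group of $p$-characters. Inductivity in degree zero gives
\begin{equation}\label{eq:ind}
r_{F_Y}(\chi|_{F_Y})=\sum_{\eta\in Y}r_F(\chi\eta),\qquad r_{F_Y}(1)=r_F(1).
\end{equation}
The second equality follows from the first by pairing $\eta$ with $\eta^{-1}$.

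\subsection{Highly ramified twists}\label{subs:DH}
Let $\chi$ be wildly ramified. Deligne--Henniart \cite[\S4]{DH81} show that there is $\gamma\in F^\times$ with $\epsilon(\beta\otimes\chi)\in\det\beta(\gamma)\cdot\mu_{p^\infty}$ for every virtual Weil representation $\beta$ of dimension $0$ that is trivial on $\Gamma_F^{a(\chi)-1}$.

Suppose that $\chi$ is a ramified $p$-character and that $\Gamma_F^{a(\chi)-1}$ acts trivially on $\s_A$. Then $\s_A\otimes\chi$ has no inertia invariants, so the monodromy operator does not affect its $\epsilon$-factor. Since $\det\s_A=1$, we get $r_F(\chi)=0$.

\subsection{The defect}
For a $p$-character $\chi$ of $F$ we define elements of $\Z/2\Z$ by
\[\rho(\chi):=\ord_p\frac{C(A/F_\chi)}{C(A/F_{\chi^p})},\qquad d(\chi):=r_F(\chi)+r_F(1)+\rho(\chi).\]
As $p-1$ is even, they do not depend on $\w$. They depend only on the group generated by $\chi$, and $d(1)=0$. If $F'/F$ is cyclic of degree $p$ and is cut out by $\chi$, we also write $d(F'/F)$ for $d(\chi)$. Thm.~\ref{thm:twist} says that $d$ vanishes.

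We shall use repeatedly that a finite abelian $p$-group with a nondegenerate skew-symmetric pairing has even length. We also need a rational variant.

\begin{lem}\label{lem:disc}
Let $\gamma$ be an isometry with $\gamma^p=1$ of a positive definite quadratic space $V$ over $\Q$, and write $\dim V=\dim V^\gamma+(p-1)m$. Then the discriminants of $V$ and $V^\gamma$ differ by $p^m$ modulo squares.
\end{lem}

\begin{proof}
On the orthogonal complement of $V^\gamma$, the form $\langle(\gamma-\gamma^{-1})x,y\rangle$ is alternating and nondegenerate, so its determinant is a square. The determinant of $\gamma-\gamma^{-1}$ on this complement is $p^m$.
\end{proof}

\section{Volumes modulo squares}\label{sect:vol}

\begin{lem}\label{lem:lattice}
Let $B\to B'$ be a quasi-isogeny of abelian varieties over $K$. Use it to identify their Lie algebras, with a common volume form, and to view $T=T_pB$ and $T'=T_pB'$ as lattices in one space $V$. Suppose that $T$ and $T'$ are both self-dual for a $\Gamma_K$-equivariant alternating pairing $V\times V\to\Q_p(1)$. Then
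\[\ord_p\frac{\vol B(K)}{\vol B'(K)}\equiv[K:\Q_p]\cdot\len(T/T\cap T').\]
\end{lem}

\begin{proof}
All cohomology is that of $\Gamma_K$. For a stable lattice $S\subset V$, let $H^1_f(S)$ be the preimage of $H^1_f(V)\simeq\Lie B$ in $H^1(S)$. We recall two facts from \cite[3.8, 3.11]{BK90}. The group $H^1_f(T)$ is the pro-$p$ part of $B(K)$, and likewise for $T'$. If $S^*$ is the dual lattice of $S$, then the annihilator of $H^1_f(S^*)$ in $H^1(V/S)$ is the image of $H^1_f(V)$.

Take $S=T\cap T'$. Then $S^*=T+T'$ and $S^*/S=N\oplus N'$, where $N=T/S$ and $N'=T'/S$ are isotropic and dual to each other. The group $H^1(N)\oplus H^1(N')$ therefore carries a perfect symmetric pairing with isotropic summands. Let $J$ be the image of $H^1_f(S^*)$ in it.

We claim that $J=J^\perp$. The second fact gives $J\subset J^\perp$. It also shows that the image of any $z\in J^\perp$ in $H^1(V/S)$ comes from some $v\in H^1_f(V)$. This $v$ dies in $H^1(V/S^*)$, so it comes from some $y\in H^1_f(S^*)$. The difference between $z$ and the image of $y$ comes from $H^0(V/S^*)$, hence from a torsion class of $H^1(S^*)$. Torsion classes lie in $H^1_f(S^*)$, which proves the claim.

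Put $I=J\cap H^1(N)$ and $I'=J\cap H^1(N')$. Write $x_N$ and $x_{N'}$ for the components of $x\in J$. The form $\langle x_N,y_{N'}\rangle$ on $J$ is skew-symmetric, and its radical is $I\oplus I'$. Thus
\[\len I+\len I'\equiv\len J=\len H^1(N).\]
Since $H^0(V)=0$, there is an exact sequence
\[0\to H^0(N)\to H^1_f(S)\to H^1_f(T)\to I\to0,\]
and a similar one for $T'$. The valuation in the statement is therefore congruent to $\len H^1(N)-\len H^0(N)-\len H^0(N')$. By local duality and the Euler characteristic formula, this equals $[K:\Q_p]\len N$.
\end{proof}

\begin{prop}\label{prop:add}
Let $Y\subset Y'$ be finite groups of $p$-characters of $K$ with $[Y':Y]=p$, and let $\chi\in Y'\setminus Y$. Then
\[d(K_{Y'}/K_Y)=\sum_{\eta\in Y}d(\chi\eta).\]
In particular, $d(\chi)=d(K_\chi/K_{\chi^p})$ for every $p$-character $\chi\neq1$.
\end{prop}

\begin{proof}
We first consider a finite extension $F/K$ and a Galois extension $L/F$ with group $\Delta\simeq(\Z/p\Z)^2$. Let $F_0,\ldots,F_p$ be the intermediate fields. We claim that
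\begin{equation}\label{eq:bicyclic}
\ord_p\frac{C(A/L)}{C(A/F)}\equiv\sum_{i=0}^p\ord_p\frac{C(A/F_i)}{C(A/F)}.
\end{equation}
Give the permutation modules $\Lambda=\Z[\Delta]\oplus\Z^p$ and $\Lambda'=\bigoplus_i\Z[\Gal(F_i/F)]$ their standard unimodular forms. Over $\Q$ they are equivariantly isometric. Indeed, each nontrivial component is $\Q(\mu_p)$, and the two forms on it are $p^{-2}\Tr(x\bar y)$ and $p^{-1}\Tr(x\bar y)$. These are exchanged by a quadratic Gauss sum. On the trivial component the forms are $\langle1\rangle^{p+1}$ and $\langle p\rangle^{p+1}$. They are isometric by the two-square theorem if $p\equiv1\bmod4$, and by the four-square theorem if $4\mid p+1$.

Such an isometry gives a quasi-isogeny $\Res_{L/F}A\times A^p\to\prod_i\Res_{F_i/F}A$. The Tate modules $T_pA\otimes\Lambda$ and $T_pA\otimes\Lambda'$ are self-dual, and the length in Lemma~\ref{lem:lattice} is a multiple of $2g$. The map on Lie algebras is induced by an $F$-linear map $L\times F^p\to\prod_iF_i$ that preserves trace forms. These two algebras have the same discriminant ideal, by the conductor-discriminant formula. So the map preserves the measures defined by $\w$. The Euler factors of the two varieties agree, and Lemma~\ref{lem:lattice} gives \eqref{eq:bicyclic}.

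For a cyclic group $Z$ of $p$-characters, let $\rho(Z)$ be the value of $\rho$ at a generator. Then
\begin{equation}\label{eq:cyclic}
\ord_p\frac{C(A/K_Y)}{C(A/K)}\equiv\sum_{Z\subset Y\text{ cyclic}}\rho(Z).
\end{equation}
This is clear for cyclic $Y$. Otherwise choose $Y_0\subset Y$ with $Y/Y_0\simeq(\Z/p\Z)^2$. A cyclic subgroup that is not contained in $Y_0$ lies in exactly one intermediate group. Hence \eqref{eq:cyclic} follows from \eqref{eq:bicyclic} by induction on $|Y|$.

Every cyclic $Z\subset Y'$ with $Z\not\subset Y$ meets $\chi Y$ in an odd number of elements, all of which generate $Z$. So \eqref{eq:cyclic} gives $\ord_p\big(C(A/K_{Y'})/C(A/K_Y)\big)\equiv\sum_\eta\rho(\chi\eta)$. Together with \eqref{eq:ind} this proves the formula. For $Y=\langle\chi^p\rangle$ the sum has an odd number of terms, all equal to $d(\chi)$.
\end{proof}

\begin{prop}\label{prop:unr}
If $K'/K$ is unramified of degree $p$, then $d(K'/K)=0$.
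\end{prop}

\begin{proof}
A twist by an unramified $p$-character changes a root number by an element of $\mu_{p^\infty}$, and N\'eron models commute with unramified base change. It remains to compare Tamagawa numbers.

Let $\Phi$ be the $p$-part of the geometric component group. Grothendieck's pairing is perfect \cite{McC86}, and with the polarization it gives a perfect symmetric pairing on $\Phi$, invariant under $\varphi_K$. Let $\Phi_0$ be the orthogonal summand fixed by the prime-to-$p$ part of $\varphi_K$. It contains the fixed points of $\varphi_K$ and of $\varphi_K^p$. If $\gamma$ is either of these two elements, then $\gamma$ has odd order on $\Phi_0$. The skew-symmetric form $\langle(\gamma-\gamma^{-1})x,y\rangle$ on $\Phi_0$ thus has radical $\Phi^\gamma$. So $\len\Phi^\gamma\equiv\len\Phi_0$ in both cases.
\end{proof}

\subsection{Uniformization}\label{subs:unif}
By \cite[Ch.~II, III]{FC90} and Galois descent, $A=G/\Lambda$ as a rigid group. Here $\Lambda$ is a lattice, and $G$ is an extension of an abelian variety $B$ with potentially good reduction by a torus $S$. Let $X$ be the character group of $S$. The polarization of $A$ gives a polarization of $B$ and an injection $\Lambda\to X$, both of degree prime to $p$. By \cite[Prop.~1.10]{Sab07} we have
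\begin{equation}\label{eq:dec}
\s_A\simeq\s_B\oplus(X\otimes\mathrm{sp}(2)),
\end{equation}
where $\mathrm{sp}(2)$ is the symplectic special representation.

Write $\Gamma=\Gamma_K$ and $I=I_K$. The valuation $v_K$ gives a homomorphism $\val:G(K)\to\Hom(X^\Gamma,\Q)$ with compact kernel. We put
\[R_K:=[\Hom(X^\Gamma,\Z):\val\Lambda^\Gamma],\qquad D_K:=\prod_{\alpha\neq1}(1-\alpha).\]
The bracket is the generalized index of two commensurable lattices, and $\alpha$ runs over the eigenvalues of $\varphi_K$ on $X^I$. Up to a $p$-adic unit, $R_K$ is the discriminant of the positive definite monodromy form on $\Lambda^\Gamma$. We factor $\w=\w_B\otimes\w_S$ and write $\w_S^\circ$ for a N\'eron form of $S/K$.

\begin{lem}\label{lem:toric}
We have $\ord_pC(A/K)\equiv\ord_p\big(C(B/K)\cdot|\w_S/\w_S^\circ|_K\cdot R_K/D_K\big)$.
\end{lem}

\begin{proof}
Choose an even $k$ such that $p^k$ kills the $p$-parts of the finite groups $H^1(K,S)$ and $H^1(K,\Lambda)$. Put $G'=G/S[p^k]$ and $A'=G'/p^k\Lambda$. Then
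\[T_pA'=p^{-k}T_pS+T_pG+p^kT_pA .\]
This lattice is self-dual, because $T_pS$ and $T_pG$ are each other's orthogonal complements in $T_pA$. The length in Lemma~\ref{lem:lattice} is $k\dim S$, so we may compute with $\vol A'(K)$ in place of $\vol A(K)$.

Multiplication by $p^k$ identifies the torus of $G'$ with $S$. This changes the volume form and the monodromy pairing by even powers of $p$. The maps $B(K)\to H^1(K,S)$ and $H^1(K,p^k\Lambda)\to H^1(K,G')$ attached to $A'$ are multiples of $p^k$, so they vanish on $p$-parts. Let $S(K)^b$ be the maximal compact subgroup of $S(K)$. The two cohomology sequences now give
\begin{equation}\label{eq:volA}
\ord_p\frac{\vol A(K)}{\vol B(K)}\equiv\ord_p\Big(|H^1(K,\Lambda)|\cdot\vol S(K)^b\cdot[\val S(K):\val\Lambda^\Gamma]\Big).
\end{equation}

Let $\mathcal S^0$ be the connected N\'eron model of $S$. The volume of $\mathcal S^0(\O_K)$ is $|\w_S/\w_S^\circ|_K\,L(X,1)^{-1}$. The Kottwitz homomorphism identifies $S(K)/\mathcal S^0(\O_K)$ with $N^{\varphi}$, where $N=(X^\vee)_I$ and $\varphi=\varphi_K$; see \cite{HR08}. It carries $S(K)^b$ onto the torsion subgroup. The natural map $N^\varphi\to N_\varphi=(X^\vee)_\Gamma$ has $|\mathrm{coker}|/|\ker|=D_K$, by \cite[Lemma~z.4]{Tat66}. The group $(X^\vee)_\Gamma$ has free quotient $\Hom(X^\Gamma,\Z)$, and its torsion is dual to $H^1(K,X)$. It follows that
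\[\vol S(K)^b\cdot[\val S(K):\val\Lambda^\Gamma]=\frac{|\w_S/\w_S^\circ|_K}{L(X,1)}\cdot|H^1(K,X)|\cdot\frac{R_K}{D_K}.\]
We substitute this into \eqref{eq:volA}. The groups $H^1(K,\Lambda)$ and $H^1(K,X)$ have the same $p$-part, and $L(A/K,1)=L(B/K,1)L(X,1)$. The lemma follows.
\end{proof}

\begin{prop}\label{prop:toric}
For $K'/K$ cyclic of degree $p$, the defects $d(K'/K)$ of $A$ and of $B$ are equal.
\end{prop}

\begin{proof}
Let $\chi$ cut out $K'$. Let $m_0$ and $m$ be the multiplicities of $1$ and $\chi$ in $X$, and put
\[z:=\det(-\varphi_K\mid(X\otimes\chi)^I),\qquad b:=a(X\otimes\chi)-a(X)-a(\chi)\dim S.\]
The root number of $X\otimes\chi\otimes\mathrm{sp}(2)$ is $w(X\otimes\chi)^2z$, and that of $X\otimes\mathrm{sp}(2)$ is $w(X)^2(-1)^{m_0}$. By \eqref{eq:dec} and \eqref{eq:square}, the values of $r_K(\chi)+r_K(1)$ for $A$ and for $B$ differ by
\begin{equation}\label{eq:diff}
\kappa_Kb+s(z)+m_0 .
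\end{equation}

We now apply Lemma~\ref{lem:toric} over $K$ and over $K'$, with $\w_S$ a N\'eron form over $K$. By the theorem of Chai--Yu and de Shalit \cite{CY01}, the valuation of a N\'eron form of a torus, relative to a N\'eron form over a splitting field, is half the Artin conductor of its character group. The induction formula for conductors then shows that the term $|\w_S/\w_S^\circ|$ over $K'$ equals $q_K^{(p-1)b/2}$. It contributes $\kappa_Kb$.

Let $e$ and $f$ be the ramification index and the residue degree of $K'/K$. Lemma~\ref{lem:disc} gives $\ord_p(R_{K'}/R_K)\equiv m+m_0\ord_pe$.

Let $D_\chi\in\Q(\mu_p)$ be the product of $1-\alpha$ over the eigenvalues $\alpha\neq1$ of $\varphi_K$ on $(X\otimes\chi)^I$. Comparing leading terms at $s=0$ in $L(X/K',s)=\prod_iL(X\otimes\chi^i,s)$, we find
\[f^{\,m_0+(p-1)m}D_{K'}=D_K\cdot N_{\Q(\mu_p)/\Q}(D_\chi).\]
We have $D_\chi/\overline{D_\chi}=(-1)^mz$. So \eqref{eq:sign} gives $\ord_p(D_{K'}/D_K)\equiv m+s(z)+m_0\ord_pf$. Since $ef=p$, the three contributions add up to \eqref{eq:diff}.
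\end{proof}

\section{Isotrivial varieties in characteristic $p$}\label{sect:charp}

\subsection{The global input}\label{subs:bsd}
Let $\Fc$ be a global function field of genus $\gamma$ with constant field $\F_Q$ of characteristic $p$. Let $\Ab/\Fc$ be an abelian variety of dimension $g$ that becomes constant over a finite Galois extension. Then $\Sha(\Ab/\Fc)$ is finite, since this holds over that extension by Milne \cite{Mil68}. By Kato--Trihan \cite{KT03}, the conjecture of Birch and Swinnerton-Dyer therefore holds for $\Ab$. That is, the $L$-function is a rational function of $U=Q^{1-s}$, its order at $U=1$ is the rank of $\Ab(\Fc)$, and its leading coefficient in powers of $1-U$ is
\begin{equation}\label{eq:bsd}
L^*=\frac{|\Sha(\Ab/\Fc)|\cdot\mathrm{Reg}}{|\Ab(\Fc)_{\rm tors}|\,|\Ab^\vee(\Fc)_{\rm tors}|}\cdot Q^{g(1-\gamma)}\prod_vC(\Ab/\Fc_v).
\end{equation}
Here $\mathrm{Reg}$ is the regulator of the $\Q$-valued pairing obtained by dividing the height pairing by $\log Q$.

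Suppose that $\Ab$ is $p$-principal. Then the denominator in \eqref{eq:bsd} has even $p$-adic valuation. So does $|\Sha|$, because the Cassels--Tate pairing on its $p$-part is perfect and skew-symmetric; see \cite[III.9]{Mil06} and \cite{PS99}.

\begin{prop}\label{prop:charp}
Let $E/F$ be a finite Galois extension of local fields of characteristic $p$, with group $G$. Let $\overline A/k_E$ be an abelian variety with a semilinear $G$-action that preserves a polarization of degree prime to $p$. Let $A/F$ be obtained from $\overline A\times_{k_E}E$ by descent. Then $d(F'/F)=0$ for every cyclic extension $F'/F$ of degree $p$.
\end{prop}

\begin{proof}
Write $F=k_F((t))$, and approximate a separable polynomial with splitting field $E$ by one over $k_F(t)$. This gives a dense $G$-stable global field $\Ec\subset E$ containing $k_E$. The field $\Fc=\Ec^G$ has a place $v_0$ with completion $F$. Descending $\overline A\times_{k_E}\Ec$ gives a $p$-principal variety $\Ab/\Fc$. It restricts to $A$ at $v_0$, and it has good reduction wherever $\Ec/\Fc$ is unramified.

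By Artin--Schreier theory and weak approximation, $\Fc$ has a character $\chi$ of order $p$ that cuts out $F'$ at $v_0$, is trivial at the other places ramified in $\Ec$, and is ramified at some further place. The field $\Fc'=\Fc_\chi$ has the same constants as $\Fc$. We compare \eqref{eq:bsd} over $\Fc'$ and over $\Fc$.

Let $m_0$ and $m$ be the orders at $U=1$ of $L(\Ab,s)$ and of $L(\Ab,\chi,s)\in\Q(\mu_p)(U)$. Let $x$ be the leading coefficient of the latter. The functional equations exchange $U$ and $U^{-1}$, and their constants are the products of the local ones \cite{Del73}. Hence
\[(-1)^{m_0}=\prod_vw(\Ab/\Fc_v),\qquad x/\bar x=(-1)^m\prod_vw(\Ab,\chi_v).\]
The quotient of the left sides of \eqref{eq:bsd} is $N_{\Q(\mu_p)/\Q}(x)$. By \eqref{eq:sign}, its valuation is congruent to $m+\sum_vs(w(\Ab,\chi_v))$.

On the right side, the ranks over $\Fc$ and $\Fc'$ are $m_0$ and $m_0+(p-1)m$. The height pairing on $\Ab(\Fc)$ is multiplied by $p$ on passing to $\Fc'$. By Lemma~\ref{lem:disc}, the regulators contribute $m_0+m$. By the Riemann--Hurwitz formula, the powers of $Q$ contribute $g\sum_v\kappa_{\Fc_v}a(\chi_v)$. The local factors above $v$ contribute $\rho(\chi_v)$. This includes the split places, where their quotient is a $(p-1)$-th power. Altogether,
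\[\sum_vd(\chi_v)=0.\]
At a place $v\neq v_0$, either $\chi_v=1$ or $\Ab$ has good reduction. In the second case $\rho(\chi_v)=0$, $w(\Ab/\Fc_v)=1$ and $w(\Ab,\chi_v)=w(\chi_v)^{2g}$. So $d(\chi_v)=0$ for all $v\neq v_0$, and hence also for $v_0$.
\end{proof}

\section{Galois action on truncated models}\label{sect:trunc}

\subsection{A normalized volume}\label{subs:nu}
Let $E/F$ be a finite Galois extension of local fields of any characteristic, with group $G$. Suppose that $A/F$ has good reduction over $E$. Its N\'eron model $\Ac/\O_E$ is an abelian scheme with a semilinear $G$-action, and $A(F)=\Ac(\O_E)^G$. The representation $\s_A$ is given by the induced action on the special fiber \cite{ST68}. We extend $|\cdot|_F$ to $E$ and put
\[\nu(A/F):=C(A/F)\big/|\w/\w_E^\circ|_F .\]
This positive real number depends neither on $\w$ nor on $E$. If $[F':F]=p$, then
\begin{equation}\label{eq:nu}
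C(A/F')/C(A/F)^p=\nu(A/F')/\nu(A/F)^p .
\end{equation}
The next lemma is a simple case of the congruences studied in \cite{Cha00}. We give a direct proof.

\begin{lem}\label{lem:trunc}
Consider two sets of data as in \ref{subs:nu}, with the same group $G$, such that both extensions have different of exponent at most $h$. Suppose that the two pairs $(\O_E/\m_E^{3h+1},\ \Ac\bmod\m_E^{3h+1})$ are $G$-equivariantly isomorphic. Then the two values of $\nu$ are equal.
\end{lem}

\begin{proof}
The action on the special fiber determines $q_F$, the ramification index $e$ of $E/F$, and $L(A/F,1)$. We must recover $\vol A(F)/|\w/\w_E^\circ|_F$. Write $\m=\m_E$, $\g=\Lie\Ac$ and $U_n=\ker(\Ac(\O_E)\to\Ac(\O_E/\m^n))$. For $n\geq1$ there is a canonical equivariant isomorphism $U_n/U_{2n}\simeq\m^n\g/\m^{2n}\g$. Choose $\theta\in\m^{-h}$ with $\Tr_{E/F}\theta=1$.

First, let $P\in\Ac(\O_E)$ be invariant modulo $U_n$, where $n>2h$. The cocycle $c_\s=\s P-P$ has values in $U_n$, and $\sum_\s\s(\theta)c_\s$ defines a class in $U_{n-h}/U_{2n-2h}$. If $Q$ lifts this class, then $P+Q$ is invariant modulo $U_{2n-2h}$. Since $2n-2h>n$, iteration gives an invariant point in $P+U_{n-h}$. Hence $[A(F):U_{h+1}^G]$ is the order of the image of $\Ac(\O_E/\m^{2h+1})^G$ in $\Ac(\O_E/\m^{h+1})$.

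Next, choose formal coordinates $x:U_1\to\m\g$ with derivative the identity, and put
\[y(P):=\sum_{\s\in G}\s\big(\theta\,x(\s^{-1}P)\big).\]
The map $y$ is equivariant. It is a power series in $x$ with linear term $x$ and with coefficients in $\m^{-h}$. So it maps $U_{h+1}$ bijectively onto $D:=\m^{h+1}\g$, with unit Jacobian. Taking invariants gives $\vol U_{h+1}^G=\vol D^G$. Moreover,
\[\vol D^G=|\w/\w_E^\circ|_F\cdot q_F^{-l/e},\]
where $l$ is the $\O_E$-length of $\g/\O_ED^G$.

It remains to recover $l$. Let $(z_i)$ be a basis of $\O_E$ over $\O_F$. Its dual basis $(z_i^*)$ lies in $\m^{-h}$, and $v=\sum_iz_i\sum_\s\s(z_i^*v)$ for every $v\in D$. Thus $\O_ED^G\supset\m^hD$, and we only need the image of $D^G$ in $D/\m^hD$. If $v\in D$ is invariant modulo $\m^{2h}D$, then $\sum_\s\s(\theta v)$ is invariant and congruent to $v$ modulo $\m^hD$. So this image is that of $(\m^{h+1}\g/\m^{3h+1}\g)^G$.
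\end{proof}

\subsection{Close local fields}\label{subs:close}
Let $F$ be a $p$-adic field with $v_F(p)\geq m$, and put $F^\flat=k_F((t))$. Deligne \cite[\S\S2, 3]{Del84} constructs an isomorphism $\Gamma_F/\Gamma_F^m\simeq\Gamma_{F^\flat}/\Gamma_{F^\flat}^m$. It respects the actions on residue fields and the ramification filtrations. It also respects $\epsilon$-factors, for suitably matched additive characters. If $E/F$ and $E^\flat/F^\flat$ are corresponding finite Galois extensions, then there is a Galois-equivariant ring isomorphism $\O_E/\m_E^m\simeq\O_{E^\flat}/\m_{E^\flat}^m$.

\begin{prop}\label{prop:deep}
Suppose that $A/K$ has potentially good reduction. There is an integer $n_0$ with the following property. If $F/K$ is cyclic and totally ramified of degree $p^n$ with $n\geq n_0$, then $d(F'/F)=0$ for every cyclic extension $F'/F$ of degree $p$.
\end{prop}

\begin{proof}
Let $L/K$ be a Galois extension of degree $N$ over which $A$ has good reduction, and let $u\geq1$ be an integer such that $\Gamma_K^u$ fixes $L$. We put
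\[u_1=up^u,\quad h_1=N(u_1+1),\quad m_1=3h_1+1,\quad b=pm_1+1,\]
\[h=pN(b+2),\quad m=3h+1,\]
and choose $n_0$ with $p^{n_0}\geq Nm$.

Let $F$ be as in the statement, and put $E=LF$. By the Hasse--Arf theorem, $F/K$ has $n$ distinct upper breaks, all positive integers. Its Herbrand function therefore satisfies $\psi_{F/K}(u)\leq u_1$, so $\Gamma_F^{u_1}$ fixes $E$. A Galois extension of degree at most $N'$ that is fixed by $\Gamma_F^{u'}$ has different of exponent at most $N'(u'+1)$. For $E/F$ this bound is $h_1$.

The choice of $n_0$ gives $v_F(p)\geq m$ and $\m_L\subset\m_E^m$. So for any finite extension $E'/E$, the N\'eron model over $\O_{E'}$ is \textit{constant} modulo $\m_{E'}^m$. That is, it is the base change of its special fiber, compatibly with the Galois actions. We put $E'=EF'$ and distinguish two cases.

\textit{Case 1: $F'/F$ is unramified or has break at most $b$.} Then $\Gamma_F^{b+1}$ fixes $E'$, so the differents of $E'/F$ and $E'/F'$ have exponents at most $h$. We transfer $F\subset F'\subset E'$ to characteristic $p$ by \ref{subs:close}. The special fiber over $k_{E'}$, with its polarization and its action of $\Gal(E'/F)$, defines a variety $A^\flat/F^\flat$ as in Prop.~\ref{prop:charp}. The models of $A$ and $A^\flat$ are both constant modulo the $m$-th power of the maximal ideal. By Lemma~\ref{lem:trunc},
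\[\nu(A/F)=\nu(A^\flat/F^\flat),\qquad\nu(A/F')=\nu(A^\flat/F'^\flat).\]
So $\rho$ is the same for both varieties, by \eqref{eq:nu}. The representations $\s_A$ and $\s_{A^\flat}$ correspond, so the terms $r$ are also the same. Prop.~\ref{prop:charp} gives $d(F'/F)=0$.

\textit{Case 2: $F'/F$ has break at least $b$.} We show that $d(F'/F)$ is the same for all such $F'$. This suffices, since Case 1 covers break exactly $b$. An extension with that break exists by \ref{subs:close} and Artin--Schreier theory, because $p\nmid b$ and $b<m$.

Let $\chi$ cut out $F'$. Since $b>u_1$, we have $r_F(\chi)=0$ by \ref{subs:DH}. For the same reason, $\Gal(E'/F')$ is identified with $G=\Gal(E/F)$, and $E'/E$ is cyclic of degree $p$ with break at least $b>pm_1$. Hence $N_{E'/E}(x)\equiv x^p$ modulo $\m_E^{m_1}\O_{E'}$ for $x\in\O_{E'}$. The norm thus induces a $G$-equivariant ring isomorphism
\[\O_{E'}/\m_{E'}^{m_1}\xrightarrow{\ \sim\ }\O_E/\m_E^{m_1},\]
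which is the $p$-th power map on $k_E$. As $m_1>h_1$, the two actions of $G$ have the same lower ramification groups. So the different of $E'/F'$ has exponent at most $h_1$.

For two choices of $F'$, the truncated rings are therefore isomorphic as $k_E$-algebras with $G$-action, and the abelian schemes over them are constant. By Lemma~\ref{lem:trunc}, $\nu(A/F')$ does not depend on $F'$. By \eqref{eq:nu}, neither does $d(F'/F)$.
\end{proof}

\section{Computation of root numbers}\label{sect:proof}

\begin{prop}\label{prop:fourier}
Suppose that $p$ is odd, that $K\neq\Q_p$, and that $A/K$ is $p$-principal with potentially good reduction. Then $d(\chi_0)=0$ for every ramified character $\chi_0$ of order $p$.
\end{prop}

\begin{proof}
Choose a uniformizer in the kernel of $\chi_0$, and let $\Xi$ be the group of all $p$-characters that are trivial on it. Then $\Xi$ is the Pontryagin dual of $1+\m_K$, and its finite subgroups cut out totally ramified extensions. By Prop.~\ref{prop:add} and Prop.~\ref{prop:deep}, the function $d$ on $\Xi$ is supported on the finite group $\Xi[p^{n_0}]$.

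Let $Z\subset\Xi$ be a subgroup isomorphic to $\Q_p/\Z_p$. We claim that
\begin{equation}\label{eq:coset}
\sum_{\eta\in Z}d(\chi\eta)=0\qquad\text{for all }\chi\in\Xi .
\end{equation}
For $\chi\in Z$ this holds because $d(\eta)=d(\eta^{-1})$ and $d(1)=0$. Let $\chi\notin Z$, and put $Y=\langle\chi^p\rangle\cdot Z[p^n]$ with $n$ large. Then $\chi\notin Y$, and $K_Y$ is a totally ramified cyclic extension of $K_{\chi^p}$ of large degree. Prop.~\ref{prop:deep} over $K_{\chi^p}$ and Prop.~\ref{prop:add} give $\sum_{\eta\in Y}d(\chi\eta)=0$. The set $\chi Y$ is a disjoint union of an odd number of cosets $\chi^{1+pi}Z[p^n]$. The sum of $d$ is the same on each of them, since $d$ is invariant under raising to the power $1+pi$. This proves \eqref{eq:coset}.

For $x\in1+\m_K$ we put
\[\widehat d(x):=\sum_{\chi\in\Xi}d(\chi)\chi(x)\in\Z[\mu_{p^\infty}]/2 .\]
The $\Z_p$-rank of $1+\m_K$ is $[K:\Q_p]\geq2$, so there is a subgroup $Z$ as above whose characters are all trivial on $x$. Grouping the sum by cosets of $Z$ gives $\widehat d(x)=0$. The group $\Xi[p^{n_0}]$ has odd order, so Fourier inversion is valid modulo $2$. Hence $d=0$ on $\Xi$.
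\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:twist} and \ref{thm:main}]
We have to show that $d(\chi)=0$. By Prop.~\ref{prop:add} we may change the base field and assume that $\chi$ has order $p$. By Prop.~\ref{prop:toric} we may assume that $A$ has potentially good reduction. Prop.~\ref{prop:unr} and Prop.~\ref{prop:fourier} leave only the case where $K=\Q_p$ and $\chi$ is ramified.

In that case let $\eta$ be unramified of order $p$, and put $L=K_\chi K_\eta$. The cases already proved give $d(\eta)=d(L/K_\chi)=d(L/K_\eta)=0$. Let $\Sigma$ be the sum of the values of $d$ on the $p+1$ subgroups of order $p$ of $\langle\chi,\eta\rangle$. Prop.~\ref{prop:add} gives
\[d(\chi)+d(L/K_\chi)=\Sigma=d(\eta)+d(L/K_\eta).\]
So $d(\chi)=0$, which proves Thm.~\ref{thm:twist}.

Under the hypothesis of Thm.~\ref{thm:main} we have $r_K(\chi)=0$ by \ref{subs:DH}. Then $d(\chi)=0$ says that $r_K(1)=\rho(\chi)$, which is the required formula.
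\end{proof}

\subsection{Residue characteristic two}\label{subs:two}
Let $p=2$. We use two results on a Weil representation $\tau$ that has no nonzero vectors fixed by wild inertia.
\begin{enumerate}
\item There is $\gamma\in K^\times$ with $\epsilon(\tau\otimes\beta)=\det\beta(\gamma)$ for all tame virtual $\beta$ of dimension $0$; see \cite[\S4]{DH81}. Taking $\beta$ unramified shows that $v_K(\gamma)\equiv\Sw(\tau)$ when $\dim\tau$ is even.
\item If $\tau$ is defined over $\overline{\Z}_3$, then the reduction of $\epsilon(\tau)$ depends only on the semisimplified reduction of $\tau$. This is \cite[Thm.~6.5]{Del73}, since $\epsilon=\epsilon_0$ here.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Wild inertia is a pro-$2$ group, so $T_3A$ is the orthogonal sum of its fixed part and of a lattice with reduction $M$. Let $\s_A=\s_{\rm t}\oplus\s_{\rm w}$ be the corresponding decomposition.

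We first show that $w(\s_{\rm t})=(-1)^{t+n}$. Tame characters are trivial on $-1$. Hence a tame summand $\tau\oplus\tau^*$ has root number $1$, and the tame part of $X\otimes\mathrm{sp}(2)$ in \eqref{eq:dec} has root number $(-1)^t$. Both contribute an even number to $n$.

Every remaining summand is irreducible and symplectic. It is induced from a character $\theta\eta$ of an unramified extension $F/K$ of even degree. Here $\eta$ is unramified quadratic, and $\theta$ has conductor $1$ and is trivial on $F_0^\times$, where $[F:F_0]=2$. Take an additive character of $K$ of level $0$. The root number of the summand is then $w(\theta\eta)=-w(\theta)$. By Fr\"ohlich--Queyrut \cite{FQ73}, $w(\theta)=\theta(\delta)$ for any $\delta\in F^\times$ of trace zero to $F_0$. We may take $\delta=\sqrt{1+4a}\in1+\m_F$ with $a\in\O_{F_0}$. So each such summand contributes $-1$, as required.

Next we pass to $K'$. The extension $K'/K$ has odd degree, so it is tame. The character $\det\Ind_{K'/K}1$ is tame of order at most $2$, hence unramified. Its value at Frobenius is the Jacobi symbol $\lege{q_K}{e}$, by Zolotarev's lemma. We apply \ref{subs:two}(1) to $\beta=\Ind_{K'/K}1-[K':K]$. Together with the induction formula, this gives
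\[w(\s_{\rm w})=\lege{q_K}{e}^{\Sw(\s_A)}w(\s_{\rm w}|_{K'}).\]

Write $\dim M=2k$. The $2$-part of $|\mathrm{Sp}_{2k}(\F_3)|$ is that of $8^kk!$. So the number of orthogonal decompositions of $M$ into planes, namely $|\mathrm{Sp}_{2k}(\F_3)|/(24^kk!)$, is odd. The group $\Gamma_{K'}$ acts on $M$ by similitudes through a $2$-group, and therefore preserves one of them. Then
\[M|_{K'}\simeq\bigoplus_i\Ind_{K_i/K'}M_i .\]
Each $M_i$ carries a perfect alternating pairing to $\mu_3$. Elliptic curves with a symplectic isomorphism $E[3]\simeq M_i$ are classified by the noncuspidal points of a twist of $X(3)$. This twist has genus zero and its Hodge bundle has degree one, so it is a projective line. Hence $E_i$ exists.

The wild part of $V_3A|_{K'}$ and $\bigoplus_i\Ind_{K_i/K'}V_3E_i$ have the same reduction modulo $3$. In particular, neither has nonzero vectors fixed by wild inertia. For the self-dual measure their $\epsilon$-factors are their root numbers, which are signs. By \ref{subs:two}(2) these signs are equal. Finally, the induction formula gives
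\[w(\Ind_{K_i/K'}\s_{E_i})=w(\Ind_{K_i/K'}1)^2\,w(E_i/K_i)=(-1,\delta_i)_{K'}\,w(E_i/K_i).\qedhere\]
\end{proof}

\subsection{An example}
We compare Thm.~\ref{thm:main} with the example at the end of \cite{Mel21}. After a translation, that curve is $y^2=P(x)$ over $\Q_5$, where
\[P(x)=x^5+\tfrac{25}{4}x^4+\tfrac{25}{2}x^3+\tfrac{35}{4}x^2+\tfrac52x+\tfrac54 .\]
Inertia acts irreducibly on the cohomology of its Jacobian $J$, and the conductor exponent is $5$. So the only break is $1/4$, and we may use the quintic subfield $F$ of $\Q_5(\mu_{25})$. We read off component groups and differentials from Newton polygons, as in \cite{Dok21}. Take $\w=\frac{dx}{y}\wedge\frac{x\,dx}{y}$. Since $P$ is Eisenstein, $C(J/\Q_5)=1$.

Let $\varpi$ be a uniformizer of $F$ of norm $5$. Then $\varpi^5\equiv5\bmod\varpi^9$ and $P(\varpi)\equiv\varpi^6/2\bmod\varpi^7$. The Newton polygon of $P(x+\varpi)$ is a single segment, from $(0,6)$ to $(5,0)$. It follows that $\w_F^\circ=\varpi\w$. The component group over $F$ is $\Z/5\Z$, and Frobenius acts on it by $\lege{2}{5}=-1$. Thus $c(J/F)=1$ and $C(J/F)=5$. Thm.~\ref{thm:main} gives $w(J/\Q_5)=-1$, in agreement with \cite{Mel21}.

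\begin{thebibliography}{DEW21}

\bibitem[Bis19]{Bis19} M.~Bisatt, \textit{Explicit root numbers of abelian varieties}, Trans. Amer. Math. Soc. 372 (2019).

\bibitem[Bis21]{Bis21} M.~Bisatt, \textit{Root number of the Jacobian of $y^2=x^p+a$}, arXiv:2102.05720.

\bibitem[BK90]{BK90} S.~Bloch and K.~Kato, \textit{$L$-functions and Tamagawa numbers of motives}, The Grothendieck Festschrift I, Birkh\"auser, 1990.

\bibitem[BKS18]{BKS18} A.~Brumer, K.~Kramer and M.~Sabitova, \textit{Explicit determination of root numbers of abelian varieties}, Trans. Amer. Math. Soc. 370 (2018).

\bibitem[\v CI16]{CI16} K.~\v Cesnavi\v cius and N.~Imai, \textit{The remaining cases of the Kramer--Tunnell conjecture}, Compos. Math. 152 (2016).

\bibitem[Cha00]{Cha00} C.-L.~Chai, \textit{N\'eron models for semiabelian varieties: congruence and change of base field}, Asian J. Math. 4 (2000).

\bibitem[CY01]{CY01} C.-L.~Chai and J.-K.~Yu, \textit{Congruences of N\'eron models for tori and the Artin conductor}, with an appendix by E.~de Shalit, Ann. of Math. 154 (2001).

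\bibitem[Del73]{Del73} P.~Deligne, \textit{Les constantes des \'equations fonctionnelles des fonctions $L$}, Lecture Notes in Math. 349, Springer, 1973.

\bibitem[Del84]{Del84} P.~Deligne, \textit{Les corps locaux de caract\'eristique $p$, limites de corps locaux de caract\'eristique $0$}, Repr\'esentations des groupes r\'eductifs sur un corps local, Hermann, 1984.

\bibitem[DH81]{DH81} P.~Deligne and G.~Henniart, \textit{Sur la variation, par torsion, des constantes locales d'\'equations fonctionnelles de fonctions $L$}, Invent. Math. 64 (1981).

\bibitem[Dok21]{Dok21} T.~Dokchitser, \textit{Models of curves over discrete valuation rings}, Duke Math. J. 170 (2021).

\bibitem[DD08]{DD08} T.~Dokchitser and V.~Dokchitser, \textit{Root numbers of elliptic curves in residue characteristic 2}, Bull. Lond. Math. Soc. 40 (2008).

\bibitem[DD10]{DD10} T.~Dokchitser and V.~Dokchitser, \textit{On the Birch--Swinnerton-Dyer quotients modulo squares}, Ann. of Math. 172 (2010).

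\bibitem[DD11]{DD11} T.~Dokchitser and V.~Dokchitser, \textit{Root numbers and parity of ranks of elliptic curves}, J. Reine Angew. Math. 658 (2011).

\bibitem[DEW21]{DEW21} V.~Dokchitser, R.~Evans and H.~Wiersema, \textit{On a BSD-type formula for $L$-values of Artin twists of elliptic curves}, J. Reine Angew. Math. 773 (2021).

\bibitem[FC90]{FC90} G.~Faltings and C.-L.~Chai, \textit{Degeneration of abelian varieties}, Springer, 1990.

\bibitem[FQ73]{FQ73} A.~Fr\"ohlich and J.~Queyrut, \textit{On the functional equation of the Artin $L$-function for characters of real representations}, Invent. Math. 20 (1973).

\bibitem[HR08]{HR08} T.~Haines and M.~Rapoport, \textit{On parahoric subgroups}, Adv. Math. 219 (2008).

\bibitem[KT03]{KT03} K.~Kato and F.~Trihan, \textit{On the conjectures of Birch and Swinnerton-Dyer in characteristic $p>0$}, Invent. Math. 153 (2003).

\bibitem[KMR13]{KMR13} Z.~Klagsbrun, B.~Mazur and K.~Rubin, \textit{Disparity in Selmer ranks of quadratic twists of elliptic curves}, Ann. of Math. 178 (2013).

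\bibitem[Kob02]{Kob02} S.~Kobayashi, \textit{The local root number of elliptic curves with wild ramification}, Math. Ann. 323 (2002).

\bibitem[KT82]{KT82} K.~Kramer and J.~Tunnell, \textit{Elliptic curves and local $\varepsilon$-factors}, Compos. Math. 46 (1982).

\bibitem[McC86]{McC86} W.~McCallum, \textit{Duality theorems for N\'eron models}, Duke Math. J. 53 (1986).

\bibitem[Mel19]{Mel19} L.~Melninkas, \textit{On the root numbers of abelian varieties with real multiplication}, arXiv:1912.10263.

\bibitem[Mel21]{Mel21} L.~Melninkas, \textit{Root numbers of $5$-adic curves of genus two having maximal ramification}, arXiv:2102.07745.

\bibitem[Mil68]{Mil68} J.~S.~Milne, \textit{The Tate--\v Safarevi\v c group of a constant abelian variety}, Invent. Math. 6 (1968).

\bibitem[Mil06]{Mil06} J.~S.~Milne, \textit{Arithmetic duality theorems}, 2nd ed., BookSurge, 2006.

\bibitem[PS99]{PS99} B.~Poonen and M.~Stoll, \textit{The Cassels--Tate pairing on polarized abelian varieties}, Ann. of Math. 150 (1999).

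\bibitem[Roh94]{Roh94} D.~Rohrlich, \textit{Elliptic curves and the Weil--Deligne group}, CRM Proc. Lecture Notes 4, Amer. Math. Soc., 1994.

\bibitem[Roh96]{Roh96} D.~Rohrlich, \textit{Galois theory, elliptic curves, and root numbers}, Compos. Math. 100 (1996).

\bibitem[Sab07]{Sab07} M.~Sabitova, \textit{Root numbers of abelian varieties}, Trans. Amer. Math. Soc. 359 (2007).

\bibitem[ST68]{ST68} J.-P.~Serre and J.~Tate, \textit{Good reduction of abelian varieties}, Ann. of Math. 88 (1968).

\bibitem[Tat66]{Tat66} J.~Tate, \textit{On the conjectures of Birch and Swinnerton-Dyer and a geometric analog}, S\'eminaire Bourbaki, Exp. 306, 1966.

\bibitem[TW11]{TW11} F.~Trihan and C.~Wuthrich, \textit{Parity conjectures for elliptic curves over global fields of positive characteristic}, Compos. Math. 147 (2011).

\bibitem[Yan26]{Yan26} R.~Yanagihara, \textit{Root numbers for twisted Fermat quotient curves II}, arXiv:2604.20167.

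\end{thebibliography}

\end{document}
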